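\documentclass[11pt]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\oper}[2]{\newcommand{#1}{\mathop{\mathrm{#2}}\nolimits} }
\oper{\tr}{tr} \oper{\SU}{SU} \oper{\U}{U} \oper{\grad}{grad}
\def\bCP{{\bf CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\bS}{\overline{\Sigma}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bproof}{\noindent{\it Proof: }}
\newcommand{\eproof}{\  q.~e.~d. \vspace{0.2in}}

\begin{document}

\title{Strong Calabi-Yau Connections with Torsion\\ on Connected Sums of Products of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Hermitian threefolds whose Bismut connection has closed torsion and zero Ricci form, using the optimal transport between two unbounded polygons. Such structures exist on $(k-1)(S^2\times S^4)\# k(S^3\times S^3)$ for every $k\geq 1$, which answers a question of Grantcharov, Grantcharov and Poon, and they can be chosen generalized K\"ahler. No other compact simply connected $6$-manifold with torsion-free cohomology has a non-K\"ahler structure of this kind. We also obtain examples on $S^1\times k(S^2\times S^3)$ for every $k\geq 1$.
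\end{abstract}

\section{Introduction}

This article is about the existence of compact non-K\"ahler threefolds with a Hermitian connection of special holonomy and closed torsion. A Hermitian manifold $(M,g,J)$ with K\"ahler form $F(A,B)=g(JA,B)$ has exactly one Hermitian connection whose torsion is a three-form, called the KT or Bismut connection. The structure is {\it CYT} if the restricted holonomy of this connection lies in $\SU(n)$, that is, if its Ricci form vanishes. It is {\it SKT}, or pluriclosed, if $dd^cF=0$. A structure with both properties is called {\it strong CYT}, or Bismut-Hermitian-Einstein.

Grantcharov, Grantcharov and Poon \cite{GGP} proved that each of the manifolds
\[
M_k=(k-1)(S^2\times S^4)\# k(S^3\times S^3),\qquad k\geq 1,
\]
has a CYT structure and an SKT structure. They asked whether a single structure can have both properties. For $k=1$ the group $\SU(2)\times\SU(2)$ is an example.

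Apostolov, Barbaro, Lee and Streets \cite{ABLS} showed that a compact non-K\"ahler strong CYT threefold is locally a toric bundle over a K\"ahler surface, whose potential solves an equation of order six. The structure is called regular if the bundle is global with smooth base, and quasi-regular if the base is an orbifold. Building on \cite{CGMS}, Apostolov, Lahdili and Lee \cite{ALL} found non-flat examples on $S^3\times S^3$ and $S^1\times S^2\times S^3$. With Rochon \cite{ALLR} they proved a gluing theorem for crepant singularities, and obtained regular examples on $M_4$, $M_6$ and $S^1\times 9(S^2\times S^3)$. This is the earlier work closest to ours. An example on $S^1\times 5(S^2\times S^3)$ is announced in \cite{Br}.

In the other direction, Streets \cite{St} proved that a regular structure on $M_k$ requires $k\leq 8$. Under hypotheses on the orbifold divisors, he showed that a quasi-regular example is finitely covered by some $M_k$, by some $S^1\times k(S^2\times S^3)$, or by $S^3\times T^3$. He asked whether infinitely many diffeomorphism types with free abelian fundamental group occur.

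We show that every manifold on this list occurs. The starting point is the following local fact, stated precisely in Proposition \ref{local}.

\

\noindent{\bf Proposition}\hspace{0.2in} Let $u(p,y)$ be a smooth convex solution of
\begin{equation}\label{MA}
\det D^2u=e^{\,p+u_p},
\end{equation}
and let $\Sigma$ be the graph of its gradient. Then $\Sigma\times\RR^4$ carries explicit strong CYT structures invariant under $\RR^4$.

\

We solve (\ref{MA}) by transporting one unbounded polygon onto another. We then prove that the Hermitian structure closes up smoothly along the sides of both polygons. The number of sides is arbitrary. Theorems \ref{main}, \ref{circle} and \ref{GK} together give our main result.

\

\noindent{\bf Theorem}\hspace{.1in} For every $k\geq 1$, the manifolds
\[
(k-1)(S^2\times S^4)\#k(S^3\times S^3)\quad\mbox{and}\quad S^1\times k(S^2\times S^3)
\]
admit strong CYT structures. The first one admits a generalized K\"ahler structure in which both Hermitian structures are strong CYT. Conversely, a compact simply connected $6$-manifold with torsion-free cohomology and a non-K\"ahler strong CYT structure is diffeomorphic to some $M_k$.

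\

The construction has no small parameter. On the base orbifold of $M_k$ it reaches every K\"ahler class which satisfies the necessary linear condition (Section \ref{classes}).

Equation (\ref{MA}) is the equation of a toric steady K\"ahler-Ricci soliton. Our passage from it to six dimensions was suggested by the T-duality between K\"ahler backgrounds with dilaton and backgrounds with torsion \cite{RSS} \cite{KKL}, although no duality is used in the proofs. Related correspondences for solitons appear in \cite{ABSU} \cite{Cu}. Brienza \cite{Br} gives a different reduction of the strong CYT equation to second order, for metrics with a parallel vector field. Viewing the graph of a transport map as a spacelike surface is an idea found in \cite{KMW}. The converse part of the theorem follows the argument of \cite{St}, with quasi-regularity removed.

We keep the conventions of \cite{GGP}. In particular $dd^c=2\ii\,\partial\bar\partial$, and $\Lambda$ is contraction with the K\"ahler form of the base.

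\section{Strong CYT connections on toric bundles}

We first recall the criterion which we shall verify. It is the converse part of \cite[Theorem 1.1]{ABLS}.

\begin{lemma}\label{bundle}
Let $(X,\omega)$ be a K\"ahler surface with Ricci form $\rho$, and suppose that $\phi=\Lambda\rho$ is positive. Let $(\theta_1,\theta_2)$ be a connection on a principal $\RR^2$-bundle over $X$, such that $d\theta_1=\rho$ and $d\theta_2$ is a primitive $(1,1)$-form. Extend the complex structure by $J\theta_1=\theta_2$. Then $F=\phi\omega+\theta_1\wedge\theta_2$ is CYT. It is strong if and only if
\begin{equation}\label{strong}
dd^c(\phi\omega)=d\theta_1\wedge d\theta_1+d\theta_2\wedge d\theta_2 .
\end{equation}
\end{lemma}
\bproof By \cite[Lemma 1 and Proposition 4]{GGP}, $J$ is integrable and the Ricci form of the KT connection is
\[
\rho^{KT}(\phi\omega)-\sum_{j=1}^2 d\left(\phi^{-1}(\Lambda d\theta_j)\,\theta_j\right).
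\]
On a complex surface $\rho^{KT}$ is conformally invariant \cite[proof of Lemma 6]{GGP}. The expression is therefore $\rho-d\theta_1=0$. The last statement follows by differentiating
\begin{equation}\label{torsion}
d^cF=d^c(\phi\omega)-\theta_1\wedge d\theta_1-\theta_2\wedge d\theta_2 .
\end{equation}
\eproof

Let $E=\RR^2\times\RR^2$, with points $(\xi,x)$ where $\xi=(p,y)$ and $x=(q,z)$. Put
\[
Q=pq+yz,\qquad t=q-p,
\]
and let $\langle\ ,\ \rangle$ be the symmetric bilinear form with $\langle e,e\rangle=Q(e)$. A {\it frame} is a triple $s_1,s_2,h$ of linear combinations of $p+q$, $y$ and $z$, such that $s_1,s_2$ are independent and
\begin{equation}\label{frame}
4Q+t^2+h^2=0\quad\mbox{on the plane}\quad \Pi=\{s_1=s_2=0\}.
\end{equation}
We shall use two frames:
\begin{align}
s&=(p+q,\ y+z), & h&=z-y; \label{frameI}\\
s&=(y+z,\ p+q-y+z), & h&=0. \label{frameII}
\end{align}

Let $u$ be a smooth convex solution of (\ref{MA}), and let $\Sigma=\{x=\nabla u(\xi)\}\subset E$. The form $Q$ induces on $\Sigma$ the Riemannian metric $\gamma=dp\,dq+dy\,dz$, whose matrix in the coordinates $\xi$ is $D^2u$. Equation (\ref{MA}) says that
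\begin{equation}\label{area}
\varpi:=e^p\,dp\wedge dy=e^{-q}\,dq\wedge dz=e^{-t/2}\,dA_\gamma .
\end{equation}
Fix a frame. Since $Q\leq 0$ on $\Pi$, the tangent planes of $\Sigma$ are transverse to $\Pi$. Hence $s_1,s_2$ are local coordinates on $\Sigma$. Write $\gamma=\sum B_{ij}\,ds_i\,ds_j$ and $\partial_j=\partial/\partial s_j$. Let $(\vartheta_1,\vartheta_2,\psi_1,\psi_2)$ be the coordinates of $\RR^4$, and define on $\Sigma\times\RR^4$
\begin{gather}
\theta_1=\sum_j\partial_jt\,d\vartheta_j-d\psi_1,\qquad
\theta_2=\sum_j\partial_jh\,d\vartheta_j-d\psi_2, \nonumber\\
J\,ds_j=2\,d\vartheta_j,\qquad J\theta_1=\theta_2,\qquad
F=2\sum_{i,j} B_{ij}\,ds_i\wedge d\vartheta_j+\theta_1\wedge\theta_2. \label{structure}
\end{gather}

\begin{proposition}\label{local}
For every frame, {\rm (\ref{structure})} is a strong CYT structure.
\end{proposition}
\bproof The functions $\zeta_j=\frac12s_j+\ii\,\vartheta_j$ are local holomorphic coordinates on $X=\Sigma\times\RR^2$. For a symmetric matrix $C$ of functions on $\Sigma$, put
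\[
\sigma(C)=\sum C_{ij}\,ds_i\wedge d\vartheta_j=\ii\sum C_{ij}\,d\zeta_i\wedge d\bar\zeta_j .
\]
Then $\ii\,\partial\bar\partial f=\sigma(D_s^2f)$ for a function $f$ on $\Sigma$.

Let $Lf$ be the divergence of $\grad_\gamma f$ with respect to $\varpi$. By (\ref{MA}), the matrix $e^p(D^2u)^{-1}$ is $e^{-q}$ times the cofactor matrix of $D^2u$, and the latter is divergence-free. So in the coordinates $\xi$,
\[
Lf=\tr\left((D^2u)^{-1}D^2f\right)-f_p .
\]
Thus $Lp=-1$ and $Ly=0$. Differentiating the logarithm of (\ref{MA}) gives $Lq=1$ and $Lz=0$. It follows that
\begin{equation}\label{harmonic}
Ls_1=Ls_2=Lh=0,\qquad Lt=2.
\end{equation}

Put $\phi=2e^{t/2}\sqrt{\det B}$, $H=2B/\phi$ and $\omega=\sigma(H)$, so that $F=\phi\omega+\theta_1\wedge\theta_2$. The cofactor matrix of $H$ is $e^{-t/2}\sqrt{\det B}\,B^{-1}$. By (\ref{area}), the equations $Ls_j=0$ say that this matrix is divergence-free in the coordinates $s$. Equivalently $\partial_1H_{2j}=\partial_2H_{1j}$, so $\omega$ is K\"ahler. They also give $Lf=\tr(B^{-1}D_s^2f)$, and therefore
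\[
\Lambda\,\sigma(D_s^2f)=\tr(H^{-1}D_s^2f)=\tfrac12\phi\,Lf .
\]
Since $\det H=e^{-t}$, the Ricci form of $\omega$ is $\sigma(D_s^2t)=d\theta_1$. By (\ref{harmonic}) its trace is $\phi$, and $d\theta_2=\sigma(D^2_sh)$ is primitive.

It remains to check (\ref{strong}). Put $V=ds_1\wedge d\vartheta_1\wedge ds_2\wedge d\vartheta_2$ and
\[
{\cal R}(C)=\partial_1^2C_{22}-2\partial_1\partial_2C_{12}+\partial_2^2C_{11}.
\]
Then $\sigma(C)^2=2\det C\cdot V$ and $dd^c\sigma(C)=2{\cal R}(C)V$. By (\ref{frame}) there are linear functions $f_1,f_2$ with $4Q+t^2+h^2=s_1f_1+s_2f_2$. Hence
\[
4B_{ij}=\tfrac12(\partial_if_j+\partial_jf_i)-\partial_it\,\partial_jt-\partial_ih\,\partial_jh .
\]
The operator ${\cal R}$ annihilates the first term, and ${\cal R}(\partial_if\,\partial_jf)=-2\det D_s^2f$ for every $f$. Therefore
\[
dd^c(\phi\omega)={\cal R}(4B)V=2(\det D_s^2t+\det D_s^2h)V=(d\theta_1)^2+(d\theta_2)^2 .
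\]
Lemma \ref{bundle} completes the proof. \eproof

\section{Solutions on polygons}\label{polygons}

Let $m,n\geq 1$. Choose {\it slopes} $a_0<\dots<a_m$ and $b_0<\dots<b_n$ with
\begin{equation}\label{slopes}
a_0<0<a_m,\qquad a_mb_0=a_0b_n=-1 .
\end{equation}
Then $1+a_ib_j\geq 0$ for all $i,j$. Put $\ell_i=q+a_iz-c_i$ and $\ell'_j=c'_j-p-b_jy$, and let
\[
P=\{x:\ \ell_0,\dots,\ell_m>0\},\qquad \Omega=\{\xi:\ \ell'_0,\dots,\ell'_n>0\}.
\]
We choose the constants so that every inequality contributes a side, and so that
\begin{equation}\label{mass}
\int_\Omega e^p\,dp\,dy=\int_Pe^{-q}\,dq\,dz .
\end{equation}
Both measures have finite moments of all orders, and (\ref{mass}) can be arranged by translating $P$. The map $(\xi,x)\mapsto(-x,-\xi)$ exchanges the roles of the two polygons. So each statement about $P$ below has a counterpart for $\Omega$.

Let $N=m+n+2$, and let $e_1,\dots,e_N\in E$ be the vectors
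\[
(-1,-a_0,0,0),\ \dots,\ (-1,-a_m,0,0),\ (0,0,1,b_0),\ \dots,\ (0,0,1,b_n),
\]
indexed cyclically. By (\ref{slopes}),
\begin{equation}\label{null}
t(e_\nu)=1,\qquad \langle e_\nu,e_\nu\rangle=\langle e_\nu,e_{\nu+1}\rangle=0 .
\end{equation}
The purpose of this section is to prove the next result.

\begin{proposition}\label{compact}
Equation {\rm (\ref{MA})} has a smooth convex solution on $\Omega$ whose gradient is a diffeomorphism onto $P$. Its graph $\iota:\Sigma\to E$ is the interior of a compact disc with corners $\bS$, with sides $D_1,\dots,D_N$ in cyclic order, such that:
\begin{enumerate}
\item[\rm (a)] if $r_\nu$ is a defining function of $D_\nu$, then $\iota+\sum_\nu(\log r_\nu)e_\nu$ is smooth on $\bS$;
\item[\rm (b)] $\langle e_\nu,\iota\rangle$ has constant boundary value along the interior of $D_\nu$;
\item[\rm (c)] $\varpi$ extends to a smooth nowhere vanishing form on $\bS$.
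\end{enumerate}
\end{proposition}

\subsection{The transport map}

Between two absolutely continuous measures of equal finite mass there is a unique transport map which is the gradient of a convex function \cite{Mc}. Suppose that the measures are given by smooth positive functions on $\RR^2$, restricted to open convex sets. Then the potential is smooth and strictly convex on the first set. This is Caffarelli's interior regularity theorem, in the form proved for unbounded sets in \cite{CF} \cite{FJ}.

We apply this in both directions to the measures in (\ref{mass}). We obtain a smooth convex solution $u$ of (\ref{MA}) such that $\nabla u:\Omega\to P$ is a diffeomorphism. Let $v=\xi\cdot x-u$ be its Legendre transform, so that $\xi=\nabla v(x)$. We identify $\Omega$, $P$ and $\Sigma$.

\begin{lemma}\label{proper}
The functions $u$ and $v$ extend continuously to $\overline\Omega$ and $\overline P$. If $x$ tends to a point of $\partial P$, then $p\to-\infty$.
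\end{lemma}
\bproof We have $\int_\Omega|\nabla u|^4e^p=\int_P|x|^4e^{-q}<\infty$. Morrey's inequality gives the first claim for $u$, and the same argument applies to $v$.

Suppose that the second claim fails. The sets $\overline\Omega\cap\{p\geq -C\}$ are compact, so some sequence in $\Sigma$ converges to a point $(\xi^*,x^*)$ with $\ell_i(x^*)=0$ for some $i$. The function
\[
\tilde u(\xi)=u(\xi)-u(\xi^*)-x^*\cdot(\xi-\xi^*)
\]
is nonnegative on $\overline\Omega$. The vector $-(1,a_i)$ lies in the recession cone of $\Omega$, and the derivative of $\tilde u$ along it is $-\ell_i<0$. Hence $\tilde u$ vanishes on the ray from $\xi^*$ in this direction. By strict convexity the ray lies in $\partial\Omega$.

We exclude this by the classical area argument in two variables. Choose affine coordinates $(\alpha,\beta)$ such that the ray contains $[-2,2]\times\{0\}$ and $\Omega$ contains $[-2,2]\times(0,1]$. As $\beta\downarrow0$, the quotient $\tilde u(\alpha,\beta)/\beta$ decreases to a limit $\eta(\alpha)\geq0$. For $\alpha,\alpha'\in[-2,2]$ and $0<\tau\leq 1$, convexity gives
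\[
\tilde u(\tau\alpha+(1-\tau)\alpha',\tau\beta)\leq\tau\,\tilde u(\alpha,\beta).
\]
So $\eta(\tau\alpha+(1-\tau)\alpha')\leq\eta(\alpha)$, and $\eta$ is constant on $(-2,2)$.

The convex function $\tilde u-\eta\beta$ is then nonnegative and $o(\beta)$, uniformly for $|\alpha|\leq\frac32$. On $(-1,1)\times(0,\epsilon)$ its $\alpha$-derivative is therefore $o(\epsilon)$ and its $\beta$-derivative is $o(1)$. Thus $\nabla u$ maps this rectangle to a set of area $o(\epsilon)$. But $\det D^2u=e^{p+q}$ has a positive lower bound there, because $q$ is bounded below on $P$. This is a contradiction. \eproof

Fix $z$. As $q$ runs through the corresponding slice of $P$, the function $p=v_q$ increases strictly, starting from $-\infty$ by Lemma \ref{proper}. Its limit as $q\to\infty$ is $p_*=\sup_\Omega p$, because $v$ lies above all its tangent planes. Hence
\[
(p,z):\Sigma\longrightarrow(-\infty,p_*)\times\RR
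\]
is a diffeomorphism. The partial Legendre transform $K^0=pq-v$ satisfies $dK^0=q\,dp-y\,dz$. In the coordinates $(p,z)$, equation (\ref{area}) reads
\begin{equation}\label{partial}
e^{-p}K^0_{pp}+e^{q}K^0_{zz}=0,\qquad K^0_{pp}>0 .
\end{equation}

\subsection{The sides}

\begin{lemma}\label{removable}
Let $U$ be a closed ball in $\CC\times\RR^l$, with coordinates $(Z,W)$ and center on $\{Z=0\}$. Let $K$ be a bounded smooth real function on $U\setminus\{Z=0\}$, invariant under rotations of $Z$, whose boundary values extend continuously to $\partial U$. Suppose that $ZK_Z\to0$ uniformly as $Z\to0$, and that
\[
K_{Z\bar Z}+A(W)\,e^{ZK_Z}\,\Delta_WK=0
\]
with $A$ smooth and positive. Suppose also that $K_{Z\bar Z}\geq0$ is not identically zero. Then $K$ extends smoothly to the interior of $U$, where $K_{Z\bar Z}>0$ and $\Delta_WK<0$.
\end{lemma}
\bproof The coefficient $\kappa=Ae^{ZK_Z}$ extends to a positive continuous function on $U$. By \cite[Corollary 9.18]{GT}, the linear equation $\tilde K_{Z\bar Z}+\kappa\Delta_W\tilde K=0$ has a solution $\tilde K\in C^0(U)\cap W^{2,r}_{\rm loc}$, with $r>l+2$, which has the boundary values of $K$. It is smooth at interior points with $Z\neq0$.

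The function $\log|Z|$ solves the same equation. Apply the maximum principle to $\pm(K-\tilde K)+\epsilon\log|Z|$ and let $\epsilon\downarrow0$. This gives $K=\tilde K$. So $\nabla K$, and hence $\kappa$, is locally H\"older continuous. Repeated use of Schauder theory shows that $K$ is smooth.

Finally, $f=K_{Z\bar Z}\geq0$ solves the elliptic equation $(f/\kappa)_{Z\bar Z}+\Delta_Wf=0$. The strong maximum principle for nonnegative solutions gives $f>0$. \eproof

\begin{lemma}\label{sides}
Near an interior point of the side $\ell_i=0$, the functions $(e^p,z)$ are smooth coordinates on $\overline P$, and $\xi-(\log\ell_i)(1,a_i)$ is smooth. Likewise $x+(\log\ell'_j)(1,b_j)$ is smooth on $\overline\Omega$ near an interior point of the side $\ell_j'=0$.
\end{lemma}
\bproof Let $K=K^0+(a_iz-c_i)p=p\,\ell_i-v$. Then $K_p=\ell_i$ and $K_z=a_ip-y$, and $K$ also satisfies (\ref{partial}). Let $z$ vary in a compact interval corresponding to interior points of the side. As $p\to-\infty$, $\ell_i$ decreases to $0$, uniformly by Dini's theorem. Let $\bar x$ be the point of the side with the same $z$ as $x$. For $p<0$, convexity gives
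\[
v(x)-v(\bar x)\leq p\,\ell_i\leq 0 .
\]
So $K\to-v(\bar x)$ uniformly.

Put $r=e^p=|Z|^2$. Then $K_p=ZK_Z$, and (\ref{partial}) becomes
\[
K_{Z\bar Z}+e^{c_i-a_iz}e^{ZK_Z}K_{zz}=0 .
\]
By Lemma \ref{removable}, $K$ is smooth in $(Z,z)$. Being rotation invariant, it is smooth in $(r,z)$, and $K_r=K_{Z\bar Z}>0$ at $r=0$. Since $\ell_i=rK_r$, the functions $(r,z)$ are coordinates on $\overline P$. Moreover $p-\log\ell_i=-\log K_r$ and $y-a_ip=-K_z$ are smooth. The statement for $\Omega$ follows by symmetry. \eproof

\subsection{The vertices}

At a vertex we compare $u$ with a smooth solution on $\bCP^2$. For $\delta>0$ let $u_0=\delta\log(1+|Z_1|^2+|Z_2|^2)$ and $\omega_0=\ii\,\partial\bar\partial u_0$. Let $\varphi$ be a smooth $T^2$-invariant function on $\bCP^2$ with $\omega_\varphi=\omega_0+\ii\,\partial\bar\partial\varphi>0$. The moment map $\mu_\varphi$ has components $Z_j\partial_{Z_j}(u_0+\varphi)$, and its image is the triangle
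\[
P_\delta=\{x_1\geq0,\ x_2\geq 0,\ x_1+x_2\leq\delta\}.
\]
We need the following weighted Calabi-Yau theorem. The method is that of Yau \cite{Yau} and Zhu \cite{Zhu}, and we recall it for completeness.

\begin{lemma}\label{weighted}
Let $q$ be an affine function on $\RR^2$, and let $dV$ be a smooth positive $T^2$-invariant volume form on $\bCP^2$. Then there is a $\varphi$ as above such that $e^{-q(\mu_\varphi)}\omega_\varphi^2$ is a constant multiple of $dV$.
\end{lemma}
\bproof We have $q(\mu_\varphi)=q(\mu_0)+Y\varphi$ for a fixed invariant real holomorphic vector field $Y$. In particular $|Y\varphi|$ has a bound independent of $\varphi$. For a given invariant function $f$ we must solve
\[
\omega_\varphi^2=e^{Y\varphi+\tau f+c}\,\omega_0^2,\qquad \int\varphi\,\omega_0^2=0
\]
for $(\varphi,c)$ at $\tau=1$. There is a solution at $\tau=0$.

Write $\Delta_\varphi=\tr_{\omega_\varphi}\ii\,\partial\bar\partial$. On invariant functions $\Delta_\varphi-Y$ has index zero. By the maximum principle, its kernel consists of the constants and its image contains no nonzero constant. So the set of solvable $\tau\in[0,1]$ is open.

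Integration bounds $c$. Hence $\log(\omega_\varphi^2/\omega_0^2)$ is bounded, and Yau's $C^0$ estimate bounds $\varphi$. The trace $S=\tr_{\omega_0}\omega_\varphi$ has a positive lower bound. The Aubin-Yau inequality reads
\[
\Delta_\varphi\log S\geq S^{-1}\Delta_0(Y\varphi+\tau f)-C\tr_{\omega_\varphi}\omega_0 .
\]
Since $Y$ is holomorphic, $\ii\,\partial\bar\partial(Y\varphi)={\cal L}_Y(\omega_\varphi-\omega_0)$. Taking traces gives $\Delta_0(Y\varphi)\geq YS-C(1+S)$. So for a large constant $A$,
\[
(\Delta_\varphi-Y)(\log S-A\varphi)\geq\tr_{\omega_\varphi}\omega_0-C' .
\]
At a maximum point of $\log S-A\varphi$ this bounds $\tr_{\omega_\varphi}\omega_0$, and hence $S$. Thus $S$ is bounded everywhere.

Now $\varphi$ is bounded in $C^{1,\beta}$, so the right side of the equation is bounded in $C^\beta$. A solution of the complex Monge-Amp\`ere equation with bounded Laplacian and positive H\"older right side satisfies an interior $C^{2,\beta'}$ estimate \cite{Wang}. Schauder theory bounds all higher derivatives. So the set of solvable $\tau$ is closed. \eproof

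\begin{lemma}\label{vertices}
The map $\xi-\sum_i(\log\ell_i)(1,a_i)$ is smooth on $\overline P$, and the map $x+\sum_j(\log\ell_j')(1,b_j)$ is smooth on $\overline\Omega$.
\end{lemma}
\bproof By Lemma \ref{sides} and symmetry, it suffices to treat a vertex of $P$. Use the coordinates $x_1=\ell_{i-1}$ and $x_2=\ell_i$, and put $\xi_j=\partial v/\partial x_j$. Then $\xi=\xi_1(1,a_{i-1})+\xi_2(1,a_i)$, and
\begin{equation}\label{vertexMA}
e^{-q}\,dx_1\,dx_2=Ce^{\xi_1+\xi_2}\,d\xi_1\,d\xi_2
\end{equation}
for a constant $C>0$. Take $\delta$ so small that $P_\delta$ lies in $\overline P$ and meets no other side. We know that $\xi_j-\log x_j$ is smooth on $P_\delta\setminus\{0\}$, and we must prove this at $0$.

Put $x_0=\delta-x_1-x_2$. Let $\chi$ be a smooth convex function on $[0,\delta)$ which vanishes on $[0,\delta/2]$ and has $\chi''(\tau)=1/(\delta-\tau)$ near $\delta$. Put $\tilde v=v+\chi(x_1+x_2)$ and $\tilde\xi=\nabla\tilde v$. Then $|\tilde\xi|\to\infty$ at every point of $\partial P_\delta$; at the vertex $0$ this is Lemma \ref{proper}. So $\tilde\xi$ is a diffeomorphism from the interior of $P_\delta$ onto $\RR^2$. We have
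\[
\det D^2\tilde v=\det D^2v+\chi''\cdot(v_{11}-2v_{12}+v_{22}).
\]
By (\ref{vertexMA}), $x_1x_2\det D^2v$ is smooth and positive on $P_\delta\setminus\{0\}$. So is $x_1x_2(v_{11}-2v_{12}+v_{22})$, which equals $x_1+x_2$ on the axes. Hence the same is true of $x_0x_1x_2\det D^2\tilde v$.

Regard $\bCP^2/T^2$ as the triangle of points $[|Z_0|^2:|Z_1|^2:|Z_2|^2]$, and define
\[
\Psi=[1:e^{\tilde\xi_1}:e^{\tilde\xi_2}]=[x_0f_0:x_1f_1:x_2f_2],
\]
where the $f_j$ are smooth and positive on $P_\delta\setminus\{0\}$. By the last paragraph, $\Psi$ is a local diffeomorphism of surfaces with corners on $P_\delta\setminus\{0\}$. It is injective on the interior, so it is an open embedding.

Push $e^{-q}dx_1dx_2$ forward by $\Psi$. The resulting density is smooth and positive on the image of $\Psi$. That image contains the compact set $\Psi(\{x_0\leq\delta/2\})$, which contains the side $Z_0=0$. Outside this compact set the density is $C\,d|Z_1|^2\,d|Z_2|^2$ in the affine chart, by (\ref{vertexMA}). So it defines a smooth positive invariant volume form $dV$ on all of $\bCP^2$.

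Apply Lemma \ref{weighted} to $q$ and $dV$. In the variables $\log|Z_j|^2$, both $\mu_\varphi$ and $(\nabla\tilde v)^{-1}$ are gradients of convex functions. Both transport the normalized measure $dV$ to the normalized measure $e^{-q}dx_1dx_2$ on $P_\delta$. By uniqueness \cite{Mc} they are equal. Near the vertex, with $r_j=e^{\xi_j}$, we therefore have
\[
x_j=r_j\,\frac{\partial(u_0+\varphi)}{\partial r_j}.
\]
The derivatives on the right are smooth in $(r_1,r_2)$ and positive at $0$. So $(r_1,r_2)$ are smooth coordinates at the vertex, and $\xi_j-\log x_j$ is smooth there. \eproof

\subsection{The two corners at infinity}

\noindent{\it Proof of Proposition \ref{compact}: }
We first join the side $\ell_m=0$ of $P$ to the side $\ell_0'=0$ of $\Omega$. Write $a,b,\ell,\ell'$ for $a_m,b_0,\ell_m,\ell'_0$, so that $ab=-1$. Put
\[
r_1=e^p,\qquad r_2=e^{az},\qquad K=K^0+(az-c_m)p-ac_0'z .
\]
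Then $(r_1,r_2)$ are global coordinates on $\Sigma$, and
\begin{equation}\label{corner}
r_1K_{r_1}=\ell>0,\qquad r_2K_{r_2}=-\ell'<0 .
\end{equation}

For small $\epsilon$, the function $K$ is smooth on $[0,\epsilon]^2\setminus\{0\}$. Along $r_1=0$ this was shown in Lemma \ref{sides}. For the other axis, take the point of the unbounded side $\ell'=0$ with a given small value of $e^p$. By Lemma \ref{sides} and $ab=-1$, the functions $\ell$ and $az-\log\ell'$ are smooth on $\overline\Omega$ near this point. Hence $(r_1,r_2)$ are coordinates on $\overline\Omega$ there, and $dK$ is smooth by (\ref{corner}).

By (\ref{corner}), $K(0,\epsilon)\leq K\leq K(\epsilon,0)$ on the square. As $K$ is convex in $p$, it follows that $0\leq K_p\leq C/(\log\epsilon-p)$. With $r_1=|Z|^2$ and $r_2=|W|^2$, where $W\in\CC$, equation (\ref{partial}) becomes
\[
K_{Z\bar Z}+a^2e^{c_m}e^{ZK_Z}K_{W\bar W}=0 .
\]
Lemma \ref{removable} shows that $K$ is smooth in $(r_1,r_2)$ at the origin, with $K_{W\bar W}<0$. So $\ell$ and $\ell'$ are smooth on the square. In this chart
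\begin{gather*}
\xi=(\log r_1)(1,a)+(0,\,a\ell'-ac_0'),\qquad x=-(\log r_2)(1,b)+(\ell+c_m,\,0),\\
\varpi=a\,dr_1\wedge d\ell'=-aK_{W\bar W}\,dr_1\wedge dr_2 .
\end{gather*}
This proves (a) and (c) on $[0,\epsilon)^2$. Changing the signs of $y$ and $z$ gives a second square, which joins the sides $\ell_0=0$ and $\ell_n'=0$.

Let $\bS$ be the union of $\overline P$, $\overline\Omega$ and the two squares, glued by the smooth transition maps above. It is Hausdorff. Indeed, near $\partial P$ the point $x$ is bounded and $p\to-\infty$, near $\partial\Omega$ the point $\xi$ is bounded, and at the two new corners $p\to-\infty$ and $z\to\mp\infty$.

To prove compactness, take a sequence in $\Sigma$ with no subsequence converging in $\overline P$ or $\overline\Omega$. Then $p\to-\infty$ and $q\to\infty$. Since $q$ is increasing in $p$ for fixed $z$, this forces $|z|\to\infty$. So a subsequence converges to one of the two corners.

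Thus $\bS$ is a compact surface with interior $\Sigma\cong\RR^2$, hence a disc. Its sides occur in the order of the vectors $e_\nu$. On $\overline P$ and $\overline\Omega$, (a) is Lemma \ref{vertices} and (c) follows from (\ref{area}). Finally, $-2\langle e_\nu,\iota\rangle$ differs by a constant from the function $\ell_i$ or $\ell_j'$ which vanishes on $D_\nu$. This gives (b). \eproof

\section{Compact total spaces}

Fix slopes and a frame, and put
\[
w_\nu=s(e_\nu)\in\RR^2,\qquad \lambda_\nu=(s_1,s_2,t,h)(e_\nu)\in\RR^4 .
\]
We say that a lattice $\Gamma\subset\RR^4$ is {\it compatible} with these data if, for every $\nu$,
\begin{enumerate}
\item[(i)] $w_\nu$ and $w_{\nu+1}$ are linearly independent;
\item[(ii)] $\lambda_\nu$ and $\lambda_{\nu+1}$ are part of a basis of $\Gamma$.
\end{enumerate}
Let $T=\RR^4/2\pi\Gamma$. Form $M$ from $\bS\times T$ by collapsing, over each side $D_\nu$, the circle generated by $\lambda_\nu$. By (ii), $M$ is a compact smooth $6$-manifold with an effective action of $T$. Its charts combine the square root of a defining function of $D_\nu$ with the angle of the collapsed circle into one complex coordinate.

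\begin{proposition}\label{extension}
Let $\Sigma$ be given by Proposition \ref{compact}, and let $\Gamma$ be compatible. Then {\rm (\ref{structure})} extends from $\Sigma\times T$ to a smooth $T$-invariant strong CYT structure on $M$.
\end{proposition}
\bproof By Proposition \ref{local}, it suffices to extend $J$ and $F$ to a smooth Hermitian structure. At the corner $D_\nu\cap D_{\nu+1}$, let $r_1,r_2$ be defining functions of the two sides. At an interior point of $D_\nu$, let $(r_1,r_2)$ be coordinates such that $r_1$ defines $D_\nu$ and $r_2>0$. In both cases (a) gives
\[
\iota=-(\log r_1)e_\nu-(\log r_2)e_{\nu+1}+R
\]
with $R$ smooth. By (b) and (\ref{null}), $\langle e_\nu,\partial R/\partial r_2\rangle$ is divisible by $r_1$, and $\langle e_{\nu+1},\partial R/\partial r_1\rangle$ is divisible by $r_2$. So the matrix of $\gamma=\langle d\iota,d\iota\rangle$ in the coordinates $\log r_j$ has the form
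\begin{equation}\label{matrix}
\begin{pmatrix} r_1f_{11}& r_1r_2f_{12}\\ r_1r_2f_{12}& r_2f_{22}\end{pmatrix}
\end{equation}
with smooth $f_{ij}$. By (\ref{null}), $r_1r_2e^t$ is smooth and positive. By (\ref{area}) and (c), the determinant of (\ref{matrix}) is then $r_1r_2$ times a smooth positive function. Therefore, up to the boundary,
\begin{equation}\label{positive}
f_{11}f_{22}-r_1r_2f_{12}^2>0,\qquad f_{11}>0,\qquad f_{22}>0 .
\end{equation}

We claim that the coordinates can be chosen so that
\begin{equation}\label{adapted}
s=-(\log r_1)w_\nu-(\log r_2)w_{\nu+1}.
\end{equation}
By (i), this equation defines new functions which are smooth positive multiples of $r_1$ and $r_2$. At a corner they are automatically coordinates. At an interior point of $D_\nu$ they are coordinates provided that $s(e)\notin\RR w_\nu$, where $e=r_2\,\partial\iota/\partial r_2$. Now $\langle e,e_\nu\rangle=0$ there, so $Q(e-ce_\nu)=Q(e)=r_2f_{22}>0$ for all $c$. Since $Q\leq0$ on $\Pi$, we get $s(e-ce_\nu)\neq0$. This proves the claim, and we assume (\ref{adapted}) from now on.

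By (i) we may write $(\vartheta,\psi)=-\beta_1\lambda_\nu-\beta_2\lambda_{\nu+1}+(0,\tilde\psi)$. Put $Z_j=\sqrt{r_j}\,e^{\ii\beta_j}$. By (ii), $(Z_1,Z_2,\tilde\psi_1,\tilde\psi_2)$ are smooth local coordinates on $M$. Since $\zeta=-w_\nu\log Z_1-w_{\nu+1}\log Z_2$, the $Z_j$ are holomorphic. By (\ref{matrix}), the Hermitian matrix of $\sigma(B)$ in these coordinates is
\[
\begin{pmatrix} f_{11}& \bar Z_1Z_2f_{12}\\ Z_1\bar Z_2f_{12}& f_{22}\end{pmatrix}.
\]
It is smooth, and it is positive definite by (\ref{positive}). In $\theta_1$ and $\theta_2$ the terms in $d\beta_j$ coming from the logarithms cancel those coming from $d\psi$, by the definition of $\lambda_\nu$. What remains is
\[
\theta_1=\tfrac12d^c(t\circ R)-d\tilde\psi_1,\qquad
\theta_2=\tfrac12d^c(h\circ R)-d\tilde\psi_2,
\]
where $d^c$ is taken in the variables $Z$. These forms are smooth, and together with $dZ_j$ and $d\bar Z_j$ they form a coframe. So $J$ and $F$ extend as required. \eproof

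\section{Examples of strong CYT structures}

\subsection{The product $S^3\times S^3$}
Take $m=n=1$, $\Omega=\{p\pm y<0\}$ and $P=\{q\pm z>0\}$. The variables separate, and $\Sigma$ is given by
\[
e^{(p+y)/2}+e^{-(q+z)/2}=1,\qquad e^{(p-y)/2}+e^{-(q-z)/2}=1 .
\]
Reading the four exponentials as squared moduli on $\CC^4$, we recognize the orbit space of $S^3\times S^3$. The next construction adds sides to $P$.

\subsection{Strong CYT structures on $(k-1)(S^2\times S^4)\#k(S^3\times S^3)$}\label{first}

We use two theorems of Oh \cite{Oh6} \cite{Oh5}. A compact simply connected spin $6$-manifold with an effective $T^4$-action, whose orbit space is a polygon with $k+3$ vertices, is diffeomorphic to $M_k$. A compact simply connected spin $5$-manifold with an effective $T^3$-action and such an orbit space is diffeomorphic to $k(S^2\times S^3)$.

\begin{theorem}\label{main}
For every $k\geq1$, the manifold $M_k$ admits a strong CYT structure. Conversely, a compact simply connected $6$-manifold with torsion-free cohomology and a non-K\"ahler strong CYT structure is diffeomorphic to some $M_k$.
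\end{theorem}
\bproof Take the frame (\ref{frameI}) and the slopes
\[
a_i=-1+\frac{2i}k\quad(0\leq i\leq k),\qquad b_0=-1,\qquad b_1=1 .
\]
The vectors $\lambda_\nu$ are
\begin{equation}\label{weights}
(-1,-a_i,1,a_i)\qquad\mbox{and}\qquad(1,b_j,1,b_j).
\end{equation}
The two families span complementary planes. Each family is an arithmetic progression, so it generates a lattice of rank two in which any two consecutive members form a basis. Let $\Gamma$ be the sum of these lattices. Then (ii) holds. The vectors $w_\nu$ are $-(1,a_i)$ and $(1,b_j)$, and (i) holds because $a_k\neq b_0$ and $a_0\neq b_1$. Proposition \ref{extension} gives a strong CYT manifold $M$.

The group $\pi_1(\Sigma\times T)=\Gamma$ maps onto $\pi_1(M)$, and each $\lambda_\nu$ maps to zero. So $M$ is simply connected. Then $H^2(M,\ZZ)$ has no torsion, so the CYT condition gives $c_1(M)=0$ and $M$ is spin. Since $N=k+3$, Oh's theorem identifies $M$ with $M_k$.

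For the converse, let $M$ be as in the statement. It is spin, as above. By \cite[Theorem 1.1]{ABLS} it has two commuting orthonormal Killing fields $V_1$ and $V_2=JV_1$. In particular its Euler characteristic is zero, so $b_3=2b_2+2$. Let $\theta_1,\theta_2$ be the dual one-forms.

Represent a class in $H^2(M,\RR)$ by a form $\alpha$ invariant under the torus generated by $V_1$ and $V_2$. Then $\alpha(V_j,\cdot)=df_j$ for invariant functions $f_j$. The cohomologous form $\alpha+d(f_1\theta_1+f_2\theta_2)$ is basic for the foliation spanned by $V_1$ and $V_2$. The class $p_1(M)$ also has a basic representative, given by the transverse Levi-Civita connection. Basic forms of degree six vanish. So the cubic form on $H^2(M,\ZZ)$ and the pairing with $p_1$ are zero. By Wall \cite{Wall}, these data and the Betti numbers classify compact simply connected spin $6$-manifolds with torsion-free cohomology. Hence $M$ is diffeomorphic to $M_k$ with $k=b_2+1$. \eproof

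\subsection{Strong CYT structures on $S^1\times k(S^2\times S^3)$}

\begin{theorem}\label{circle}
For every $k\geq1$, the manifold $S^1\times k(S^2\times S^3)$ admits a strong CYT structure whose metric is a Riemannian product.
\end{theorem}
\bproof Put $l=2k-1$ and
\[
\delta=\frac{l^2+l+2}{2l},\qquad \delta'=\frac{l^2+l+2}{l(l+1)(l+2)} .
\]
Take the frame (\ref{frameII}) and the slopes
\[
a_i=1+(2i-l)\delta\quad(0\leq i\leq k),\qquad b_j=-1+(l+2j)\delta'\quad(j=0,1).
\]
They satisfy (\ref{slopes}), because
\[
a_0=-\frac{l(l+1)}2=-\frac1{b_1},\qquad a_k=\frac{(l+1)(l+2)}{2l}=-\frac1{b_0}.
\]

The vectors $w_\nu$ are $(-a_i,a_i-1)$ and $(b_j,1+b_j)$. The determinant of two vectors in the same family is the difference of their slopes. At each of the two remaining corners it is $\pm(a-1)^2/a$, where $a=a_0$ or $a_k$. So (i) holds.

The vectors $\lambda_\nu$ lie in $\RR^3\times\{0\}$. In the basis $(-1,0,1)$, $\delta(-1,1,0)$, $\delta'(1,1,0)$ of $\RR^3$ they are
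\[
(1,-l,0),\ (1,2-l,0),\ \dots,\ (1,1,0),\ (1,0,l),\ (1,0,l+2).
\]
Since $l$ is odd, they generate the lattice $\Gamma_0$ of integer vectors with even coordinate sum. The differences of cyclically consecutive vectors are
\[
(0,2,0),\qquad(0,-1,l),\qquad(0,0,2),\qquad(0,-l,-l-2).
\]
All of these are primitive in $\Gamma_0$. As every $\lambda_\nu$ has first coordinate $1$, condition (ii) holds for $\Gamma=\Gamma_0\oplus\ZZ$.

Proposition \ref{extension} gives a strong CYT structure on $M=Y_k\times S^1$, where $Y_k$ is a $5$-manifold with an effective $T^3$-action. The metric is a product because $\theta_2=-d\psi_2$. As in Theorem \ref{main}, $Y_k$ is simply connected. So $H^2(M,\ZZ)$ has no torsion, $c_1(M)=0$, and $Y_k$ is spin. Its orbit space has $k+3$ vertices, and Oh's theorem gives $Y_k\cong k(S^2\times S^3)$. \eproof

\section{Generalized K\"ahler structures}

A generalized K\"ahler structure consists of two SKT structures $(g,J_+)$ and $(g,J_-)$ with the same metric and with $d^c_+F_+=-d^c_-F_-$ \cite{Gu}.

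\begin{theorem}\label{GK}
Let $(g,J)$ be one of the structures on $M_k$ constructed in Theorem \ref{main}. There is an isometric involution $\kappa$ such that $(g,J,\kappa^*J)$ is generalized K\"ahler. In particular, both of its Hermitian structures are strong CYT.
\end{theorem}
\bproof The linear map $\kappa(\vartheta,\psi)=(\psi,\vartheta)$ sends each vector in (\ref{weights}) to itself or to its negative. So it preserves $\Gamma$ and the collapsed circles, and it induces a smooth involution of $M_k$ covering the identity of $\bS$.

In the frame (\ref{frameI}) we have $s=x+\xi$ and $(t,h)=x-\xi$. Hence the matrix
\[
S=\frac{\partial(t,h)}{\partial(s_1,s_2)}=(D^2u-I)(D^2u+I)^{-1}
\]
is symmetric, and $4B=I-S^2$. Summing over repeated indices, put $\alpha_l=S_{lj}\,d\vartheta_j$, so that $\theta_l=\alpha_l-d\psi_l$. The metric is
\[
g=\gamma+4B_{ij}\,d\vartheta_i\,d\vartheta_j+\theta_1^2+\theta_2^2
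=\gamma+|d\vartheta|^2+|d\psi|^2-2S_{lj}\,d\psi_l\,d\vartheta_j .
\]
So $\kappa$ is an isometry. Next, using $\partial_rS_{li}=\partial_iS_{lr}$, we compute
\[
d^c\sigma(2B)=-4\,\partial_rB_{ij}\,d\vartheta_r\wedge d\vartheta_i\wedge ds_j
=S_{li}\,\partial_rS_{lj}\,d\vartheta_r\wedge d\vartheta_i\wedge ds_j=\alpha_l\wedge d\alpha_l .
\]
By (\ref{torsion}),
\[
d^cF=d\psi_l\wedge d\alpha_l=dS_{lj}\wedge d\vartheta_j\wedge d\psi_l .
\]
As $S$ is symmetric, $\kappa^*d^cF=-d^cF$. This is the required identity. \eproof

\section{Remarks}

\subsection{Orbifolds}
In Theorems \ref{main} and \ref{circle} the plane $\{\vartheta=0\}$ is rational with respect to $\Gamma$. So the structures are quasi-regular, with toric base. The base $X_k$ of $M_k$ is the toric surface whose fan has the rays $w_\nu$, in the lattice which they generate. Each $w_\nu$ is primitive, so $X_k$ has only isolated singularities. Together with the flat KT connection on $S^3\times T^3$, our examples realize every manifold in the conclusions of \cite[Theorems 1.3 and 1.4]{St}. For $k\geq 9$ a singular base cannot be avoided on $M_k$, by \cite[Theorem 1.2]{St}.

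The surface $X_k$ is obtained from $(\bCP^1\times\bCP^1)/\ZZ_k$ by resolving one point of type $A_{k-1}$. K\"ahler classes with small exceptional curves belong to the regime studied by gluing in \cite{ALLR}. We show next that no smallness is needed.

\subsection{K\"ahler classes and non-uniqueness}\label{classes}
Let $C_\nu\subset X_k$ be the invariant curve over $D_\nu$. By the Poincar\'e-Lelong formula, $[d\theta_2]=2\pi\sum h(e_\nu)[C_\nu]$. A K\"ahler form as in Lemma \ref{bundle} must have zero intersection number with this class. This is the only constraint.

\begin{proposition}
Every K\"ahler class on $X_k$ which is orthogonal to $[d\theta_2]$ contains the form $\omega$ of one of the structures in Theorem \ref{main}.
\end{proposition}
\bproof Put $A_\nu=\int_{D_\nu}e^{-q}|dz|$ for a side of $P$, and $A_\nu=\int_{D_\nu}e^p|dy|$ for a side of $\Omega$. For $f=p,y,q,z$, the form $\varpi(\grad_\gamma f,\cdot)$ is respectively
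\[
e^{-q}dz,\qquad -e^{-q}dq,\qquad e^pdy,\qquad -e^pdp .
\]
These forms are smooth on $\bS$. With the boundary orientation we get
\[
\int_{D_\nu}\varpi(\grad_\gamma f,\cdot)=f(e_\nu)A_\nu
\]
for every linear function $f$. The moment map of $\omega$ satisfies $d\mu_j=\sum H_{ij}ds_i$. Up to a common sign, the forms above for $f=s_1$ and $f=s_2$ are $d\mu_2$ and $-d\mu_1$. So the area of $C_\nu$ is $cA_\nu$, where $c>0$ depends only on the lattice.

Now take a class as in the statement, and define $A_\nu>0$ by requiring that its area on $C_\nu$ be $cA_\nu$. Then $\sum f(e_\nu)A_\nu=0$ for $f=s_1,s_2$ by the linear relations among the $[C_\nu]$, and for $f=h$ by hypothesis. So this holds for $f=p+q,y,z$. Writing $A_i$ and $A_j'$ for the numbers attached to $a_i$ and $b_j$, we have
\[
\sum A_i=\sum A_j',\qquad \sum a_iA_i=0,\qquad\sum b_jA_j'=0 .
\]

Let $\eta(\tau)$ be the continuous function with $\eta(0)=0$ and slope $-a_i$ on consecutive intervals of length $A_i$. It is concave, zero at both ends and positive in between. The curve $q=-\log\eta$, $dz=-d\tau/\eta$ bounds a polygon $P$ with the given slopes and the given numbers $A_i$. Its mass is $\int_Pe^{-q}=\sum A_i$. Construct $\Omega$ in the same way. Then (\ref{mass}) holds, and the resulting $\omega$ has the prescribed areas. These determine its class. \eproof

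The classes in question form a cone of dimension $k$. Rescaling $\omega$ does not change $\phi\omega$, so we obtain a family of strong CYT structures on $M_k$ with $k-1$ parameters.

\subsection{Remaining questions}
The converse in Theorem \ref{main} assumes that the cohomology is torsion-free. Our manifolds have an effective $T^4$-action, so by Oh's theorem the method cannot produce simply connected examples with torsion. We also do not decide which of the manifolds $M_k$ with $k\leq8$, beyond $k=1,4,6$, admit a regular strong CYT structure.

\end{document}
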